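# Exact minimax constants and sharp adaptation in $L_p$ for direct and biased density estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Efromovich (2004) determined the exact cost of biased sampling for squared error over Sobolev ellipsoids, the setting of Pinsker's theorem. We treat every $L_p$ loss with $1\le p<\infty$, every Hölder ball, and the Sobolev balls of the regular zone, in every dimension. We prove that the exact asymptotic minimax constant exists, and that one estimator attains it on all these classes simultaneously. We also determine how the local constant depends on the density and on the biasing function. The results cover direct data and Gaussian white noise as well. The main tool is a prior obtained by shuffling the small-scale pieces of a single function.

## 1. Introduction

### 1.1 Setting

Let $I=[0,1]^d$ and let $f$ be a density on $I$. In the *density model* we observe independent $Y_1,\dots,Y_n$ with density
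$$g=wf/\mu(f),\qquad \mu(f)=\int wf .$$
The biasing function $w$ is known, Riemann integrable, and bounded away from $0$ and $\infty$. Direct data correspond to $w\equiv1$. Put $v_f=\mu(f)f/w$.

In the *white noise model* we observe $f+n^{-1/2}\dot W$, and we put $v_f\equiv1$ and $\mu(f)=1$.

For $s>0$ let $k=\lceil s\rceil-1$. If $s\in\mathbb N$, let $Du=\nabla^su$ and let $\nu$ be Lebesgue measure on $I$. Otherwise let
$$Du(x,y)=\frac{\nabla^ku(x)-\nabla^ku(y)}{|x-y|^{s-k}},\qquad \nu(dx,dy)=\frac{dx\,dy}{|x-y|^d}\ \text{ on } I\times I .$$
Tensors carry the Euclidean norm. For $1\le q\le\infty$ put $[u]=\|Du\|_{L_q(\nu)}$. This is the usual Hölder seminorm for $q=\infty$ and the usual Sobolev seminorm for $q<\infty$. We assume throughout that
$$1\le p<\infty,\qquad q(2s+d)>pd,\qquad sq>d\ \text{ or }\ (s,q)=(d,1).\tag{1}$$
The second condition defines the regular zone, and the third makes the functions bounded. Both always hold for Hölder classes. Define $\beta$ and $r\in(0,\infty)$ by
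$$\beta=\frac{s}{2s+d},\qquad \frac1p=\frac{1-2\beta}{q}+\frac\beta r .$$

For a positive density $f_0\in C^\infty(I)$, $L>0$ and $0<\rho\le\infty$, let
$$F=F(f_0,L,\rho)=\{\text{densities } f:\ [f-f_0]\le L,\ \|f-f_0\|_\infty\le\rho\}.$$
The ordinary ball is $F(1,L,\infty)$. Small $\rho$ gives local classes as in Golubev (1991) and Efromovich (2004). In white noise we take $f_0=0$ and $\rho<\infty$, and drop the word "densities". Finally, let
$$R_n(\hat f,f)=(E_f\|\hat f-f\|_p^p)^{1/p},\qquad R_n(F)=\inf_{\hat f}\sup_{f\in F}R_n(\hat f,f).$$

### 1.2 Previous results

The rate $n^{-\beta}$ and rate-adaptive estimation are classical (Bretagnolle and Huber 1979; Lepskii 1991; Donoho et al. 1996). For rates with biased data see Wang, Wang and Zhou (2013). The main results on exact constants are as follows.

* **$p=q=2$.** Pinsker (1980) found the constant. Efromovich and Pinsker (1982, 1984) and Efromovich (1985) treated densities and sharp adaptation. Efromovich (2004) treated biased data, addressing the question of Cox (1969) of how biasing affects density estimation.
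* **$p=q=\infty$.** The constant is due to Korostelev (1993), Donoho (1994), and Korostelev and Nussbaum (1999).
* **Squared error on Besov balls defined by wavelet coefficients.** Donoho and Johnstone (1998) characterized the minimax risk, and Zhang (2005) attained it adaptively. An equivalent norm preserves rates but not constants, so these results do not give the constant for, say, the Lipschitz ball.
* **$L_p$ loss on analytic classes.** See Guerre and Tsybakov (1998).

To my knowledge, no sharp adaptive estimator was known for a Hölder ball under any $L_p$ loss with $p<\infty$. In the density model I know of no earlier proof that the constant exists for such a ball, even for Lipschitz densities under $L_1$ or $L_2$ loss.

### 1.3 New results

All three theorems hold in both models.

**Theorem 1 (existence and sharp adaptation).** Fix $d,p,w$ and an integer $\bar s$. There is an estimator $\hat f_n$, depending only on these, with the following property. For all $s\le\bar s$ and $q$ satisfying (1), and all $f_0,L,\rho$, the two limits below exist and
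$$\lim_n n^\beta\sup_{f\in F}R_n(\hat f_n,f)=\lim_n n^\beta R_n(F)\in(0,\infty).$$

**Theorem 2 (the effect of biasing).** There is a constant $A=A(s,q,p,d)\in(0,\infty)$, the same in both models, such that
$$\lim_{\rho\to0}\ \lim_{n}\ n^\beta R_n\big(F(f_0,L,\rho)\big)=A\,L^{1-2\beta}\,\|v_{f_0}\|_r^{\beta}.$$

**Theorem 3 (global formulas).** Let $\rho$ be arbitrary.

(a) If $s\notin\mathbb N$, or $s=1$, or $d=1$, or $q=2$, then
$$\sup_{f\in F}\ n^\beta R_n(\hat f_n,f)\big/\|v_f\|_r^{\beta}\ \longrightarrow\ A L^{1-2\beta},$$
and no estimator has a smaller lower limit.

(b) Put $L(f)=(L^q-[f-f_0]^q)^{1/q}$, with $L(f)=L$ if $q=\infty$. If $s\notin\mathbb N$, the limit in Theorem 1 equals
$$A\sup_{f\in F}L(f)^{1-2\beta}\|v_f\|_r^\beta .$$

For direct data and $r\le1$ we have $\|v_f\|_r\le1$, with equality at the uniform density. In the cases listed in (a), this gives $R_n(F(1,L,\infty))\sim AL^{1-2\beta}n^{-\beta}$. The condition $r\le1$ always holds for $L_1$ loss.

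**Corollary (Cox's question).** Locally at $f_0$, one direct observation is worth $\|v_{f_0}\|_r/\|f_0\|_r$ biased ones. This ratio is minimized exactly by
$$w\propto f_0^{(r-1)/(r+1)}.$$
For nonuniform $f_0$, direct sampling is optimal if and only if $r=1$.

*Proof.* Since $v_f=f^2/g$ and $\int g=1$, Hölder's inequality gives
$$\int f^{2r/(r+1)}\le\Big(\int v_f^r\Big)^{1/(r+1)},$$
with equality exactly when $g\propto f^{2r/(r+1)}$ almost everywhere. ∎

For $p=q=2$ we have $r=1$, and the ratio is Efromovich's coefficient $\int f_0w\int f_0/w$. His conclusion that biasing always hurts when $I$ is the support is thus special to $r=1$. For Lipschitz densities on $[0,1]$, the best choice is $w\propto f_0^{-1/2}$ under $L_1$ loss and $w\propto f_0^{-1/5}$ under $L_2$ loss.

There are two limitations. The constant $A$ is characterized variationally in Section 6.2, not in closed form. The estimator involves a diagonal argument, and no rate is claimed for the remainder terms.

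### 1.4 Method

Cut a function into small blocks. Consider the Bayes risk of denoising one block when the prior is the empirical distribution of the blocks. Section 5 shows that one estimator attains this oracle risk. Section 4 shows that the oracle risk is a minimax lower bound, because the blocks can be resampled independently without leaving the class. Neither step requires knowing a least favorable prior.

The oracle is in the spirit of Robbins (1951) and Zhang (2005). Selecting a local rule by its estimated loss comes from universal denoising (Weissman et al. 2005; Sivaramakrishnan and Weissman 2008). Gluing with cutoffs is borrowed from $\Gamma$-convergence (Dal Maso 1993).

## 2. Rescaling and gluing

Let $\mathcal W$ be the space with norm $[u]+\|u\|_1$, and let $\|\cdot\|_*$ be the $W^{k,q}(I)$ norm. Let $\Pi$ be the $L_2(I)$ projection onto polynomials of degree at most $k$. Sums and averages of $q$th powers are read as maxima when $q=\infty$.

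We use the following standard facts (Adams and Fournier 2003; Di Nezza et al. 2012).

* $\|u\|_\infty+\|u\|_*\le C([u]+\|u\|_1)$. The term $\|u\|_1$ can be dropped if $\Pi u=0$.
* Bounded subsets of $\mathcal W$ are relatively compact in $\|\cdot\|_*$ and in every $L_t$ with $t<\infty$. If $sq>d$, they are also relatively compact in $C(I)$.
* For every $\gamma>0$, $\|u\|_*\le\gamma[u]+C_\gamma\|u\|_1$ (Ehrling's inequality).

For a cube $B=x_B+bI$ put
$$u_B(x)=b^{-s}u(x_B+bx),\qquad U_B=(1-\Pi)u_B .$$
For disjoint cubes, a change of variables gives
$$\sum_B|B|\,[u_B]^q\le[u]^q.\tag{2}$$

We call the cubes $Q$ of a dyadic partition of side $H$ *cells*. By the first fact above,
$$\operatorname{osc}_Qf\le CH^s[f_Q]+C|Q|^{-1}\int_Q|f-\operatorname{mean}_Qf|.$$
Since $F$ is relatively compact in $L_1$ and $1/w$ is Riemann integrable, it follows that
$$\sup_{f\in F}\ \operatorname{avg}_Q\operatorname{osc}_Qv_f\to0\qquad(H\to0).\tag{3}$$

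Let $S_j$ consist of the functions that are polynomials of degree at most $\bar s$ on each dyadic cube of side $2^{-j}$. Let $P_j$ be the orthogonal projection onto $S_j$, and let $\Delta_l=P_l-P_{l-1}$. Put $q'=\min(p,q)$. By (1),
$$\vartheta:=q'(s+d/2)-pd/2>0.$$
By (2), with $B$ ranging over the dyadic cubes of side $b=2^{1-l}$,
$$\operatorname{avg}_B\|(\Delta_lu)(x_B+b\,\cdot)\|_p^{q'}+\|u-P_lu\|_{q'}^{q'}\le C(2^{-ls}[u])^{q'}.\tag{4}$$

An *$\eta$-cutoff* is a function $\chi\in C_c^\infty((0,1)^d)$ with $0\le\chi\le1$ that equals $1$ on a cube $I^\circ$ of volume at least $1-\eta$. Put
$$\Xi z=\chi\Big(z-\frac{\int\chi z}{\int\chi}\Big).$$
This is a self-adjoint contraction on $L_2$: it multiplies by $\sqrt\chi$, projects orthogonally to $\sqrt\chi$, and multiplies by $\sqrt\chi$ again.

We also use the mollification
$$u^{t}(x)=\int u((1-t)x+ty)\,\chi(y)\,dy\Big/\int\chi .$$
It is smooth on $I$. Since $sq\ge d$, it satisfies $[u^t]\le[u]$.

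**Lemma 1 (gluing).** Let $B$ range over finitely many disjoint cubes in $I$, and let $u,z^B\in\mathcal W$. Define $\tilde u$ by $\tilde u_B=u_B+\Xi z^B$ on the cubes and $\tilde u=u$ elsewhere. Then $\int\tilde u=\int u$ and
$$[\tilde u]\le\Big([u]^q+\sum_B|B|\big(\|Du_B+\chi Dz^B\|_{L_q(\nu)}^q-[u_B]^q\big)\Big)^{1/q}+C_\chi\Big(\sum_B|B|\,\|z^B\|_*^q\Big)^{1/q}.$$
Here $\chi$ acts in the variable $x$. For $q=\infty$ the first term means $\max([u],\max_B\|Du_B+\chi Dz^B\|_\infty)$.

*Proof.* We first show that
$$\|D(\Xi z)-\chi Dz\|_{L_q(\nu)}\le C_\chi\|z\|_*.$$
For integer $s$ this is Leibniz's rule. For other $s$, the difference is the sum of
$$\nabla^kz(y)\,\frac{\chi(x)-\chi(y)}{|x-y|^{s-k}}$$
and the order-$(s-k)$ difference quotient of a function whose $W^{1,q}$ norm is at most $C_\chi\|z\|_*$. Both obey the bound because $s-k<1$.

After rescaling, this controls the points, or pairs of points, lying in one cube. For noninteger $s$ we must also bound $D(\tilde u-u)$ on the other pairs. The perturbation on $B$ is supported at distance at least $c_\chi b$ from $B^c$, and $|y|^{-(s-k)}$ belongs to $L_q(\{|y|>c_\chi\},|y|^{-d}dy)$. So these pairs also contribute at most a multiple of the last term. The triangle inequality finishes the proof. ∎

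## 3. The problem on one block

A *prior* is a finitely supported law $\pi$ on $\mathcal W$. Put $[\pi]=(E_\pi[U]^q)^{1/q}$. Let $\|\cdot\|_{(p)}$ be the $L_p$ norm for the product of probability and Lebesgue measure. For $U\sim\pi$ and $X=U+\sigma\dot W$, define
$$\operatorname{Bay}(\pi,\sigma)=\inf_{\hat U}\|\hat U(X)-U\|_{(p)}.$$

Randomization does not lower this infimum. It is nondecreasing in $\sigma$, and its $p$th power is concave in $\pi$. It is unchanged by adding a fixed function, changing sign, or reflecting the cube. Writing $c\pi$ for the law of $cU$, we have $\operatorname{Bay}(c\pi,c\sigma)=c\operatorname{Bay}(\pi,\sigma)$.

**Lemma 2.** Let $[\pi]\le L$, $\sigma\le1$ and $l_0=\lfloor\log_2\sigma^{-2/(2s+d)}\rfloor$. There are functions with $\operatorname{tail}(i)\to0$ as $i\to\infty$ and $\kappa(\eta)\to0$ as $\eta\to0$, depending on $L$ but not on $\pi$ or $\sigma$, such that the following hold.

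(a) $(1-P_{l_0+i})U$ has an estimator with error at most $\operatorname{tail}(i)\sigma^{2\beta}$ in $\|\cdot\|_{(p)}$.

(b) If $G$ is a set of (outcome, $x$) pairs of measure at least $1-\eta$, then every estimator satisfies
$$\operatorname{Bay}(\pi,\sigma)\le\|(\hat U-U)1_G\|_{(p)}+\kappa(\eta)\sigma^{2\beta}.$$

(c) If $\pi$ and a prior $\pi'$ can be coupled so that $P(\|U-U'\|_\infty>\eta\sigma)\le\eta$, then
$$\operatorname{Bay}(\pi,\sigma)\le\operatorname{Bay}(\pi',\sigma)+\kappa(\eta)\sigma^{2\beta}.$$

(d) $\operatorname{Bay}(\pi,\sigma)\le C(1+[\pi])^{1-2\beta}\sigma^{2\beta}$, with $C$ independent of $L$.

*Proof.* (a) At level $l=l_0+i$, each vector $\theta=(\Delta_lU)(x_B+b\,\cdot)$ in (4) is observed with Gaussian noise $\xi$ of scale $\tau\asymp2^{id/2}\sigma^{2\beta}$. Keep the observation if its norm exceeds $i\tau$, and otherwise estimate by zero. The error is at most
$$C\min(\|\theta\|_p,i\tau)+C\|\xi\|_p\,1\{\|\xi\|_p>i\tau/2\}.$$
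By (4), the $p$th power of the error at this level has mean at most
$$C\sigma^{2\beta p}\big(i^p2^{-i\vartheta}L^{q'}+2^{idp/2}e^{-ci^2}\big).$$
The $p$th roots of these bounds are summable in $i$.

(b) Let $\tilde U$ be $P_{l_0+i}X$ plus the estimator in (a). Its error is the error in (a) plus a Gaussian field with pointwise variance at most $C2^{id}\sigma^{4\beta}$. Given $\delta>0$, choose $i$ and then $K$ so that
$$Z=(|\tilde U-U|-K\sigma^{2\beta})_+\quad\text{satisfies}\quad\|Z\|_{(p)}\le\delta\sigma^{2\beta}.$$
Clip $\hat U$ pointwise to the interval $\tilde U\pm K\sigma^{2\beta}$. The resulting error is at most $\min(|\hat U-U|,2K\sigma^{2\beta})+Z$. This proves (b) with $2K\eta^{1/p}+\delta$ in place of $\kappa(\eta)$. Take the infimum over $\delta$.

(c) The laws of the observations given $U$ and given $U'$ are within $\|U-U'\|_2/\sigma$ in total variation. So we can couple them so that, with probability at least $1-2\eta$, both $X=X'$ and $\|U-U'\|_\infty\le\eta\sigma$. Apply (b) to a nearly optimal estimator for $\pi'$, and enlarge $\kappa$.

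(d) Rescale by $1+[\pi]$ and use $\tilde U$ with $i=0$. ∎

**Lemma 3.** Let the priors $\pi_n$ be supported in one bounded subset of $\mathcal W$. Given $\zeta\sim\pi_n$, observe a Poisson process on $I$ with intensity $\lambda_n(1+e_n\zeta)$. Suppose that the known functions $\lambda_n,e_n$ satisfy
$$\|e_n\|_\infty\to0,\qquad \limsup_n\|\lambda_ne_n^2\|_\infty\le\sigma^{-2}.$$
Then the Bayes risk for $\zeta$ in $\|\cdot\|_{(p)}$ is at least $\operatorname{Bay}(\pi_n,\sigma)-o(1)$.

*Proof.* We may restrict to uniformly bounded estimators. In both experiments the Hellinger distance between parameters $\zeta,\zeta'$ is at most $C\|\zeta-\zeta'\|_2$. By total boundedness in $L_{\max(p,2)}$, we may therefore assume that all the priors live on one finite set $\{\zeta_i\}$.

Pass to a subsequence on which the weights and the matrices $M_{ij}=\int\lambda_ne_n^2\zeta_i\zeta_j$ converge. The log-likelihood ratios against $\zeta=0$ are
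$$\ell_i=\sum_{\text{points}}\log(1+e_n\zeta_i)-\int\lambda_ne_n\zeta_i.$$
Their jumps tend to zero. Under $\zeta=0$ they therefore converge jointly to a normal vector with means $-M_{ii}/2$ and covariance $M$.

The $p$th power of the Bayes risk is
$$E_0\inf_a\sum_i\pi_n(\zeta_i)e^{\ell_i}\|a-\zeta_i\|_p^p.$$
The integrand is nonnegative and continuous in the weights and in $\ell$. By Fatou's lemma, the lower limit is at least the corresponding risk in the Gaussian shift experiment with Gram matrix $M$.

Finally, $M\le\sigma^{-2}(\langle\zeta_i,\zeta_j\rangle)$ as quadratic forms. So that experiment is obtained from $\zeta+\sigma\dot W$ by applying a contraction and adding independent noise. ∎

### The oracle

Partition $I$ into $N^d$ *blocks* of side $1/N$. Let $\pi(u,N)$ be the law of $U_B$ for a uniformly chosen block $B$.

A *step function* $\bar v$ takes a value $v_Q>0$ on each cell. For $N$ a multiple of $1/H$ and $\varepsilon>0$, put $\pi_Q=\pi(u_Q,HN)$ and $\sigma_Q=\varepsilon\sqrt{v_Q}$. The oracle risk is
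$$O(u)=O(u;N,\varepsilon,\bar v)=\varepsilon^{-2\beta}\big(\operatorname{avg}_Q\operatorname{Bay}(\pi_Q,\sigma_Q)^p\big)^{1/p}.$$

We always have $\bar v\le V$ for a fixed $V$, and $\varepsilon^2V\le1$. By (2), $[\pi_Q]\le[u_Q]$. Lemma 2(d) and Hölder's inequality then show that cells of total volume $\gamma$ contribute at most
$$C(1+[u])^{1-2\beta}V^\beta\gamma^{\beta/r}\tag{5}$$
to $O(u)$. In particular, $O$ is bounded on bounded sets.

We say that $N=N_n$ is *matched to $\varepsilon$*, along an infinite set of $n$, if
$$\varepsilon_n:=(N^{2s+d}/n)^{1/2}\to\varepsilon.$$
In that case $n^\beta N^{-s}\to\varepsilon^{-2\beta}$.

## 4. The oracle is a lower bound

**Proposition 4.** Fix $F$ and $V$, and let $\gamma>0$ be small. Let $\bar v\le V$ be a step function whose cells make the left side of (3) at most $\gamma^2$. There is $\varepsilon_0>0$ with the following property. If $N_n$ is matched to some $\varepsilon<\varepsilon_0$, and $f_n\in F$ satisfy $\|v_{f_n}-\bar v\|_1\le\gamma^2$, then
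$$\liminf_n\big(n^\beta R_n(F)-O(f_n-f_0)\big)\ge-C(\gamma+\gamma^{\beta/r}).$$
The constant $C$ does not depend on $\gamma$, $\bar v$, $\varepsilon$ or the sequences.

*Proof.* Put $u=f_n-f_0$. Call a cell *good* if $v_Q\le v_{f_n}+\gamma$ on it. The other cells have total volume at most $2\gamma$.

Let $\delta=C_0\gamma$ and $f'=f_0+(1-\delta)u$. In the density model, positivity of $f_0$ gives $v_{f'}\ge(1-\delta)^2(v_{f_n}+c\delta)$. So for a suitable $C_0$, in both models,
$$v_{f'}\ge(1-\delta)^2v_Q\quad\text{on good cells.}\tag{6}$$

*Step 1: group similar blocks.* Fix a small $\eta$ and an $\eta$-cutoff. Since $[\pi_Q]\le H^{-d/q}L$, there is $K$ such that
$$\mathcal K=\{U:\Pi U=0,\ [U]\le K\}$$
has $\pi_Q$-probability at least $1-\eta$ for all $Q$ and $n$.

The projections $P_t$ converge to the identity in $L_2$, uniformly on $\mathcal K$. By Ehrling's inequality we can therefore choose $t$, and a mesh for a cubic grid in $S_t$, such that
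$$C_\chi\|U-U'\|_*\le\delta L/2\tag{7}$$
whenever $U,U'\in\mathcal K$ and $P_tU,P_tU'$ lie in the same grid box. These choices do not depend on $\varepsilon$ or $n$.

A uniformly shifted grid separates $P_tU$ from $P_t(U+\sigma_Q\dot W)$ with probability $O(\varepsilon)$. So for small $\varepsilon$ we can choose a shift, for each $Q$ and $n$, that makes this probability at most $\eta$ under $\pi_Q$.

In each good cell, sort the blocks with $U_B\in\mathcal K$ into *groups* according to the box containing $P_tU_B$. For a grouped block $B\subset Q$, let $B^*$ be uniform in its group, and put
$$\beta_B=\operatorname{Bay}(\text{law of }\Xi U_{B^*},\sigma_Q).$$
Put $\beta_B=0$ for all other blocks.

Since $\Xi$ is a contraction, from $X=U+\sigma_Q\dot W$ we can simulate an observation of $\Xi U$ with the same noise level. On $I^\circ$, the function $U-\Xi U$ is the constant $\int\chi U/\int\chi$, which can be estimated with error $O(\varepsilon)$. So within the group of $B$, we can estimate $U$ on $I^\circ$ with error at most $\beta_B+C_\chi\varepsilon$.

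Under $\pi_Q$, use the estimator for the group indicated by the box of $P_tX$. Apply Lemma 2(b), with $G$ the set where $U\in\mathcal K$, the box is correct, and $x\in I^\circ$. Together with (5) this gives
$$O(u)\le\varepsilon^{-2\beta}(\operatorname{avg}_B\beta_B^p)^{1/p}+C_\chi\varepsilon^{1-2\beta}+C\kappa(3\eta)+C\gamma^{\beta/r}.\tag{8}$$
Choose $\eta$, and then $\varepsilon_0$, so that the two middle terms are at most $\gamma$.

*Step 2: shuffle.* Draw the $B^*$ independently. Apply Lemma 1 on the grouped blocks with $z^B=U_{B^*}-U_B$, and put $\tilde f=f_0+(1-\delta)\tilde u$. The key identity is
$$Du_B+\chi Dz^B=(1-\chi)DU_B+\chi DU_{B^*}.$$
For $q=\infty$ its norm is at most $L$. For $q<\infty$, convexity gives
$$\|Du_B+\chi Dz^B\|^q_{L_q(\nu)}-[u_B]^q\le\int\chi\,\big(|DU_{B^*}|^q-|DU_B|^q\big)\,d\nu .$$
The right sides are independent and bounded by $K^q$ in absolute value. Their expectations sum to zero over each group.

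By Hoeffding's inequality and (7), $[\tilde u]\le(1+\delta)L$ except with probability $e^{-cN^d}$. Also $\int\tilde f=\int f'$ and $\|\tilde f-f'\|_\infty=O(N^{-s})$. The function $f'$ satisfies the pointwise constraints of $F$ with a fixed margin. So for large $n$, $\tilde f\in F$ except with probability $e^{-cN^d}$.

*Step 3: bound the Bayes risk.* We may restrict to uniformly bounded estimators, so the exceptional event is negligible.

In the density model, replace the sample by a Poisson process of intensity $n'w\tilde f/\mu(f')$, where $n'=n(1+1/\log n)$. Its points are independent draws from the correct biased density. Since $\mu(\tilde f)/\mu(f')=1+O(N^{-s})$, there are at least $n$ points except with superpolynomially small probability. Hence $R_n(F)$ is at least the Poisson Bayes risk minus $o(n^{-\beta})$.

The blocks are now independent problems, and the $p$th power of the loss is additive over them. On a grouped block rescaled to $I$, the intensity is $\lambda_n(1+e_n\Xi z^B)$ with
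$$\lambda_n=\frac{n'N^{-d}wf'}{\mu(f')},\qquad e_n=\frac{(1-\delta)N^{-s}}{f'}.$$
By (6),
$$\lambda_ne_n^2=\frac{(1-\delta)^2n'}{n\varepsilon_n^2v_{f'}}\le\frac{1+o(1)}{\sigma_Q^2}.$$
Lemma 3 holds for arbitrary sequences, so it applies uniformly over the blocks. Therefore
$$n^\beta R_n(F)\ge(1-\delta)\,\varepsilon^{-2\beta}(\operatorname{avg}_B\beta_B^p)^{1/p}-o(1).$$
In white noise the blocks are already independent Gaussian problems, and the same bound follows directly from (6). Combine it with (8) and the boundedness of $O$. ∎

## 5. One estimator attains the oracle

### 5.1 Estimating risks

We estimate $h=f/\mu(f)$ and multiply the result by Cox's estimator $\hat\mu=n/\sum_i w(Y_i)^{-1}$.

Keep a Poisson number of the observations, with mean $n-n^{2/3}$. Except with superpolynomially small probability, this produces a Poisson process. We write $n$ again for its mean size. The measure
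$$Z=n^{-1}\sum_i\delta_{Y_i}/w(Y_i)$$
has mean $h\,dx$. In white noise, $Z$ is the observation and $\hat\mu=1$.

Put
$$T_n=\exp((\log n)^{2/3}),\qquad J_n=\{j:T_n\le2^{jd}\le n/T_n\},\qquad j_+=\max J_n,\qquad \tau_j=(2^{jd}/n)^{1/2}.$$
*Overwhelming probability* means probability $1-O(n^{-a})$ for every $a$, uniformly over $\|h\|_\infty\le K$, for each fixed $K$.

Fix integers $t_0\le t$. At level $j\in J_n$, use the dyadic blocks of side $b=2^{t_0-j}$. Define $y_B\in S_t$ by
$$\langle y_B,z\rangle=(n/b^d)^{1/2}\int_Bz((x-x_B)/b)\,Z(dx),\qquad z\in S_t.$$
Then $y_B=\theta_B+\xi_B$, where $\theta_B=(nb^d)^{1/2}P_t\big(h(x_B+b\,\cdot)\big)$ and the $\xi_B$ are independent and centered. Their covariances $\Sigma_B$, and unbiased estimates $\hat\Sigma_B$ of them, are given by
$$\langle\Sigma_Bz,z\rangle=\int_Iz^2\,(h/w)(x_B+b\,\cdot),\qquad\langle\hat\Sigma_Bz,z\rangle=\frac1{nb^d}\sum_{Y_i\in B}\frac{z((Y_i-x_B)/b)^2}{w(Y_i)^2}.$$
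In white noise both are the identity.

**Lemma 5.** Fix $K$ and $\delta>0$, and suppose that $\|h\|_\infty\le K$. Each conclusion below holds with overwhelming probability, simultaneously for all $j\in J_n$.

(a) Let $\Psi(\xi,\theta,x,\Sigma)$ be uniformly continuous on sets where $\xi$ and $\Sigma$ are bounded, with $|\Psi|\le C(1+|\xi|^p)$. Then $\operatorname{avg}_B\Psi(\xi_B,\theta_B,x_B,\hat\Sigma_B)$ is within $\delta$ of
$$\operatorname{avg}_BE\,\Psi(\mathcal N(0,\Sigma_B),\theta_B,x_B,\Sigma_B).$$

(b) Let $\Gamma(\theta,x,\Sigma)$ be bounded and uniformly continuous on sets where $\Sigma$ is bounded. Then there is a statistic that is within $\delta$ of $\operatorname{avg}_B\Gamma(\theta_B,x_B,\Sigma_B)$.

*Proof.* (a) Each $\xi_B$ is Gaussian, or is a compensated Poisson sum with bounded covariance and jumps $O(T_n^{-1/2})$. So it has uniformly exponential tails and is uniformly asymptotically normal. Also $\hat\Sigma_B-\Sigma_B$ has variance $O(1/T_n)$. Hence the mean of each summand differs from its Gaussian counterpart by a uniform $o(1)$.

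With overwhelming probability all $|\xi_B|\le\log^2n$. There are at least $cT_n$ independent blocks. After truncation, Hoeffding's inequality bounds the probability of a fixed deviation by $2\exp(-cT_n/\log^{4p}n)$.

(b) Cut $\Gamma$ off continuously outside the bounded range of possible $\Sigma_B$. Choose a Schwartz kernel $\mathsf k$ on $S_t$ with compactly supported Fourier transform such that $|\Gamma*\mathsf k-\Gamma|\le\delta/2$, where the convolution is in $\theta$.

Let $\mathsf k_\Sigma$ have Fourier transform $\hat{\mathsf k}(z)e^{\langle\Sigma z,z\rangle/2}$. Then $\tilde\Gamma=\Gamma*\mathsf k_\Sigma$ is bounded and uniformly continuous, and
$$E\,\tilde\Gamma(\theta+\mathcal N(0,\Sigma),x,\Sigma)=(\Gamma*\mathsf k)(\theta,x,\Sigma).$$
By (a), the statistic $\operatorname{avg}_B\tilde\Gamma(y_B,x_B,\hat\Sigma_B)$ works. ∎

A *rule* consists of integers $k'\le\bar s$ and $t_0\le t$, together with a continuous $S_t$-valued function $\varphi(y,x,\Sigma)$ vanishing at infinity. Here $y$ ranges over the orthogonal complement in $S_t$ of the polynomials of degree at most $k'$. We extend $\varphi$ to all $y\in S_t$ by projection. Fix a countable list of rules that is uniformly dense for each $(k',t_0,t)$.

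A rule and a level give the following estimator of $P_jh$:
$$\hat h_{j,\varphi}(x_B+b\,\cdot)=(nb^d)^{-1/2}\big(P_{t_0}y_B+\varphi(y_B,x_B,\hat\Sigma_B)\big).$$
Its Gaussian risk is
$$G_{j,\varphi}=(nb^d)^{-1/2}\big(\operatorname{avg}_B\Gamma_\varphi(\theta_B,x_B,\Sigma_B)\big)^{1/p},$$
where
$$\Gamma_\varphi(\theta,x,\Sigma)=E\|P_{t_0}\xi+\varphi(\theta+\xi,x,\Sigma)\|_p^p,\qquad\xi\sim\mathcal N(0,\Sigma).$$

### 5.2 The fine levels

At level $l\in J_n$ take $t_0=t=1$. Write $y'_B,\theta'_B,\xi'_B$ for the images of $y_B,\theta_B,\xi_B$ under $P_1-P_0$. Put
$$m_l=\operatorname{avg}_B\min(\|\theta_B'\|_p,1)^p,\qquad\omega(m)=\Big(\int_0^m\log^{2p}(e/x)\,dx\Big)^{1/p}.$$
On $[0,1]$ the function $\omega$ is increasing and concave, and $\omega(m)\asymp m^{1/p}\log^2(e/m)$. The next lemma uses a crude relative of false discovery rate thresholding (Abramovich et al. 2006).

**Lemma 6.** There are estimators $\hat\Delta_l$ and a statistic $\hat\Lambda$ such that, with overwhelming probability, $\hat\Lambda\le C(1+\|h\|_\infty)$ and
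$$\|\hat\Delta_l-\Delta_lh\|_p\le\hat\Lambda\,\tau_l\,\omega(m_l)\qquad\text{for all }l\in J_n.$$

*Proof.* Let $\bar g\ge1$ be the largest average of $g$ over a dyadic cube of level $j_+$, and let $\hat g$ be its empirical version. With overwhelming probability, $\bar g/2\le\hat g\le2\bar g$. In white noise take both equal to $1$.

Bernstein's inequality gives a constant $C_1$ such that
$$P(\|\xi'_B\|_p>C_1\bar gz)\le e^{-2z}\qquad(z\ge1).$$
Let $M$ be the number of blocks. The $i$th largest $\|\xi'_B\|_p$ exceeds $C_1\bar g\log^2(eM/i)$ with probability at most
$$(eM/i)^ie^{-2i\log^2(eM/i)}\le e^{-c\log^2M}.$$
Since $M\ge cT_n$, with overwhelming probability this happens for no $i$ and no $l$.

Put $\lambda_i=(2C_1\hat g+1)\log^2(eM/i)$. Let $\hat\theta$ have the fewest nonzero entries subject to the following constraint: for every $i$, the $i$th largest $\|y'_B-\hat\theta_B\|_p$ is at most $\lambda_i$. One solution keeps the fewest largest $y'_B$ needed.

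The vector $\theta^\circ_B=\theta_B'1\{\|\theta'_B\|_p>1\}$ is feasible and has at most $Mm_l$ nonzero entries. So $\hat\theta-\theta^\circ$ has at most $2Mm_l$ nonzero entries, and
$$\sum_B\|\hat\theta_B-\theta^\circ_B\|_p^p\le2^p\sum_{i\le\min(2Mm_l,M)}\lambda_i^p\le C\hat g^pM\omega(m_l)^p.$$
Also $\sum_B\|\theta'_B-\theta^\circ_B\|_p^p\le Mm_l$. Rescale $\hat\theta$ to obtain $\hat\Delta_l$, and take $\hat\Lambda=C\hat g$. ∎

### 5.3 The estimator

For each integer $K$, Lemma 5 provides statistics $\hat G_{j,\varphi}$ and $\hat m_l\in[0,1]$, and a threshold $n_K$, with the following property. If $n\ge n_K$ and $\|h\|_\infty\le K$, then with probability at least $1-n^{-2p}$,
$$\|\hat h_{j,\varphi}-P_jh\|_p\le\hat G_{j,\varphi}\le G_{j,\varphi}+\tau_j/K,\qquad m_l-1/K\le\hat m_l\le m_l\tag{9}$$
for all $j,l\in J_n$ and the first $K$ rules. Take the $n_K$ strictly increasing, and at sample size $n$ use the largest $K$ with $n_K\le n$.

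Choose $(\hat\jmath,\hat\varphi)$ among these levels and rules to minimize
$$\hat G_{j,\varphi}+\hat\Lambda\sum_{j<l\le j_+}\tau_l\,\omega(\hat m_l).$$
Put
$$\hat h=\hat h_{\hat\jmath,\hat\varphi}+\sum_{\hat\jmath<l\le j_+}\hat\Delta_l .$$
The estimator $\hat f_n$ is $\hat\mu\hat h$ clipped to $[-n,n]$. It does not involve $s,q,L,\rho$ or $f_0$. Its randomization can be averaged out without increasing the risk.

**Lemma 7.** Let $j_0=\lfloor(\log_2n)/(2s+d)\rfloor$. Fix any rule $\varphi$, and let $j-j_0$ be bounded and at least $i\ge0$. Uniformly for $f$ in a bounded subset of $\mathcal W$,
$$n^\beta R_n(\hat f_n,f)\le n^\beta\mu(f)G_{j,\varphi}+\operatorname{tail}(i)+o(1).$$
Here $\operatorname{tail}(i)\to0$ as $i\to\infty$, and it does not depend on $\varphi$.

*Proof.* Since $|G_{j,\varphi}-G_{j,\varphi'}|\le\tau_j\sup\|\varphi-\varphi'\|_p$ and $\tau_j=O(n^{-\beta})$, we may assume that $\varphi$ is on the list.

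Work on the events of (9) and Lemma 6. By concavity,
$$\omega(m_l)\le\omega(\hat m_l)+\omega(\min(m_l,1/K)).$$
Use this bound for $l>\hat\jmath$, then the minimizing property of $(\hat\jmath,\hat\varphi)$, and then $\sum_{l\le j}\tau_l\le C\tau_j$. The result is
$$\|\hat h-P_{j_+}h\|_p\le G_{j,\varphi}+\tau_j/K+C\hat\Lambda\tau_j\omega(1/K)+2\hat\Lambda\sum_{j<l\le j_+}\tau_l\omega(m_l).$$
The two middle terms are $o(n^{-\beta})$.

For $l=j_0+a$, (4) gives $m_l\le C2^{-aq'(s+d/2)}$. Hence
$$\tau_l\omega(m_l)\le Cn^{-\beta}(1+a)^22^{-a\vartheta/p},$$
and summing over $a>i$ gives the tail term.

By (4), the boundedness of $h$, and $\vartheta>0$,
$$\|h-P_{j_+}h\|_p^p\le C2^{-j_+sq'}=n^{-sq'/d+o(1)}=o(n^{-\beta p}).$$
Finally, $|\hat\mu-\mu(f)|\le n^{-1/2}\log n$ with overwhelming probability. Because of the clipping, all failure events together contribute $O(1/n)$. ∎

**Proposition 8.** Let the parameters $f_n$ be bounded in $\mathcal W$, with $v_{f_n}\le\bar v\le V$, and let $\psi\in C^\infty(I)$. If the $N_n$ are powers of two matched to $\varepsilon$, then
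$$\limsup_n\big(n^\beta R_n(\hat f_n,f_n)-O(f_n-\psi)\big)\le C\sqrt V\,\varepsilon^{1-2\beta}.$$

*Proof.* Let $\pi_{n,Q}$ be the priors in the definition of $O(f_n-\psi)$. They are tight on $L_2$. So we may pass to a subsequence on which they converge weakly and $\mu(f_n)\to\mu$. Fix $\delta>0$ and a large $t_0$.

*Step 1: one fixed rule for each cell.* For $\Pi U=0$ put $X^\circ=U+\sigma_Q(1-\Pi)\dot W$, which is sufficient for $U$. For measurable $L_p$-valued $\phi$, define
$$\varrho(\phi,U)=E\|P_{t_0}(X^\circ-U)+\phi(X^\circ)\|_p^p.$$
This is the risk of $P_{t_0}X^\circ+\phi$ as an estimator of $P_{t_0}U$. Subtract the estimator of Lemma 2(a) from a nearly optimal estimator of $U$. For $t_0$ large and all $n$, this gives
$$\inf_\phi\Big(\int\varrho(\phi,U)\,d\pi_{n,Q}\Big)^{1/p}\le\operatorname{Bay}(\pi_{n,Q},\sigma_Q)+\delta.$$

Replace $\phi$ by zero wherever $\|\phi\|_p>K$. This can increase the loss only when $\|P_{t_0}(X^\circ-U)\|_p>K/2$. So the cost tends to zero as $K\to\infty$, uniformly in $\phi$ and $U$.

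The functions $\varrho(\phi,\cdot)$ with $\|\phi\|_p\le K$ are uniformly bounded. They are also equicontinuous on $L_2$, by the total variation bound used in Lemma 2(c) and uniform integrability. Hence their integrals converge uniformly in $\phi$ under weak convergence of the priors. A bounded $\phi$ that is nearly optimal for the limit law is therefore nearly optimal for all large $n$.

By martingale convergence and Lusin's theorem, this $\phi$ can be approximated in probability under the limit law by uniformly bounded, continuous, compactly supported, $S_t$-valued functions of $P_tX^\circ$, for all large $t$. We obtain one $t\ge t_0$ and such functions $\phi_Q$ satisfying, for large $n$,
$$\Big(\int\varrho(\phi_Q\circ P_t,U)\,d\pi_{n,Q}\Big)^{1/p}\le\operatorname{Bay}(\pi_{n,Q},\sigma_Q)+2\delta.\tag{10}$$

*Step 2: transfer to the data.* Take $j=\log_2N_n+t_0$. For blocks $B\subset Q$,
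$$\varepsilon_n\mu(f_n)\theta_B=P_t(f_n)_B,\qquad\varepsilon_n^2\mu(f_n)^2\Sigma_B\le\varepsilon_n^2v_Q\,\mathrm{Id}.$$
By Taylor's theorem, $(1-\Pi)\psi_B=\Theta(x_B)+o(1)$ uniformly. Here $\Theta$ is a continuous polynomial-valued function, which is zero if $s\notin\mathbb N$.

For $x\in Q$ define
$$\varphi(y,x,\Sigma)=(\varepsilon\mu)^{-1}E\,\phi_Q\big((1-\Pi)(\varepsilon\mu y+\xi^+)-P_t\Theta(x)\big),$$
where $\xi^+\sim\mathcal N\big(0,(\sigma_Q^2\mathrm{Id}-\varepsilon^2\mu^2\Sigma)_+\big)$.

To make $\varphi$ a rule, cut it off at large $\Sigma$ and interpolate continuously across the faces of the cells. The interpolation affects an arbitrarily small fraction of the blocks, each of bounded risk. So its cost below can be made at most $\delta$.

For $\xi\sim\mathcal N(0,\Sigma_B)$, the vector $\varepsilon\mu\xi+\xi^+$ has covariance $\sigma_Q^2\mathrm{Id}+o(1)$. The signal in the argument of $\phi_Q$ is $(1+o(1))P_tU_B+o(1)$, and these errors are negligible by tightness. Split off the polynomial noise $\varepsilon\mu\Pi\xi$, which has size $O(\sigma_Q)$, and apply Jensen's inequality in $\xi^+$. Then (10) gives
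$$\varepsilon\mu\big(\operatorname{avg}_{B\subset Q}\Gamma_\varphi(\theta_B,x_B,\Sigma_B)\big)^{1/p}\le\operatorname{Bay}(\pi_{n,Q},\sigma_Q)+3\delta+C\sigma_Q+o(1).$$
Since $(nb^d)^{-1/2}=N_n^{-s}\varepsilon_n$, it follows that
$$n^\beta\mu(f_n)G_{j,\varphi}\le O(f_n-\psi)+3\delta\varepsilon^{-2\beta}+C\sqrt V\varepsilon^{1-2\beta}+o(1).$$
Apply Lemma 7. Then let $t_0\to\infty$ and $\delta\to0$. ∎

## 6. Proofs of the theorems

### 6.1 Sharp adaptation

Take any $f_n\in F$ along any infinite set of $n$, and a small $\gamma$. Choose cells that make the left side of (3) at most $\gamma^2/4$. Pass to a subsequence on which each $\sup_Qv_{f_n}$ converges, and let $v_Q$ be its limit plus $\gamma^2/8$. For large $n$,
$$v_{f_n}\le\bar v,\qquad\|v_{f_n}-\bar v\|_1\le\gamma^2/2.\tag{11}$$

Doubling $N$ multiplies $\varepsilon_n$ by a fixed factor. So along a further subsequence, there are powers of two matched to some $\varepsilon>0$, which can be made as small as we like. Propositions 4 and 8 both apply there. Since the sequence $f_n$ and the number $\gamma$ were arbitrary,
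$$n^\beta\sup_{f\in F}R_n(\hat f_n,f)-n^\beta R_n(F)\to0.\tag{12}$$

Both terms are bounded, by (5). The classical Assouad bound with shrinking bumps (Bretagnolle and Huber 1979; Tsybakov 2009) gives $\liminf n^\beta R_n(F)\ge c>0$, with $c$ independent of $\rho$.

This proves Theorem 1 except for the existence of the limit, which is shown in Sections 6.3 and 6.4.

### 6.2 The constant, and proof of Theorem 2

Define
$$a(\sigma,\rho)=\sigma^{-2\beta}\limsup_{N\to\infty}\ \sup\big\{\operatorname{Bay}(\pi(u,N),\sigma):[u]\le1,\ \|u\|_\infty\le\rho\big\}.$$
Let $A^+(\rho)$ and $A^-(\rho)$ be its upper and lower limits as $\sigma\to0$. They are finite by Lemma 2(d), and they decrease to limits $A^\pm$ as $\rho\downarrow0$. We will show that $A^+=A^-$. Their common value is $A$.

**Upper bound.** Let $f_n,\psi,\bar v$ be as in Proposition 8, with $\limsup[f_n-\psi]\le L'$ and $\|f_n-\psi\|_\infty\le\rho'$. We claim that for every $\delta>0$,
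$$\limsup_n n^\beta R_n(\hat f_n,f_n)\le A^+(\rho'H^{-s}/\delta)\,(L'+\delta)^{1-2\beta}\|\bar v\|_r^\beta.\tag{13}$$

Pass to subsequences as in Section 6.1, and let $L_Q=\delta+\lim[(f_n-\psi)_Q]$. By (2), $\operatorname{avg}_Q L_Q^q\le(L'+\delta)^q$. By scaling,
$$\varepsilon^{-2\beta}\operatorname{Bay}(\pi_{n,Q},\sigma_Q)\le\big(a(\sigma_Q/L_Q,\rho'H^{-s}/\delta)+o(1)\big)\,L_Q^{1-2\beta}v_Q^\beta.$$
Apply Hölder's inequality with $1/p=(1-2\beta)/q+\beta/r$, use Proposition 8, and let $\varepsilon\to0$. This proves (13).

**Lower bound.** Suppose that $\psi=0$, or that $s\notin\mathbb N$ and $\psi$ is smooth. Suppose that $f_1=f_0+\psi\in F$ satisfies the pointwise constraints of $F$ strictly, and that $L'>0$ satisfies $[\psi]^q+L'^q<L^q$. We claim that
$$\liminf_n n^\beta R_n(F)\ge A^-L'^{\,1-2\beta}\|v_{f_1}\|_r^\beta.\tag{14}$$

Take $\gamma$ and $\bar v$ as in Proposition 4, with $\|v_{f_1}-\bar v\|_1<\gamma^2$. Choose $L_Q\propto v_Q^{r/q}$ with $\operatorname{avg}_QL_Q^q=L'^q$. This choice gives equality in Hölder's inequality above.

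Fix an $\eta$-cutoff, then a small $\rho_0$, and then a small $\varepsilon$. Put $\sigma'_Q=\sigma_Q/L_Q$. By the definition of $A^-$, there are functions $u^Q$ with $[u^Q]\le1$ and $\|u^Q\|_\infty\le\rho_0$, and integers $N_Q$, such that
$$\operatorname{Bay}(\pi(u^Q,N_Q),\sigma_Q')\ge(A^--\gamma)\,\sigma_Q'^{\,2\beta}.$$
We may take $N_Q$ so large that a fraction at least $1-2\eta$ of its blocks lie in $I^\circ$.

For large $N$, fill each cell $Q$, apart from a vanishing fraction, with cubes $T$ consisting of $N_Q^d$ blocks. Apply Lemma 1 with base function $\psi$ and $z^T=L_Qu^Q$.

We have $[\psi_T]\to0$ uniformly. By Ehrling's inequality, $\|u^Q\|_*$ is small when $\rho_0$ is small. So $[\tilde u]\le L$ for large $N$. Also $\tilde u\to\psi$ uniformly, and hence $f_0+\tilde u\in F$.

In the copy of $I^\circ$ inside each $T$, the blocks of $\tilde u$ are those of $L_Qu^Q$, up to polynomials of degree at most $k$ and a uniform $o(1)$. Lemma 2(c) therefore gives
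$$O(\tilde u)\ge(A^--\gamma)L'^{\,1-2\beta}\|\bar v\|_r^\beta-C\kappa(3\eta).$$
This construction works for every large multiple $N$ of $1/H$. So Proposition 4 applies along the full sequence of $n$. Let $\eta\to0$ and then $\gamma\to0$ to obtain (14).

**Equality of $A^+$ and $A^-$.** Work in white noise, with one cell and $\bar v=1$. In the preceding argument we may choose $\varepsilon$ so that $a(\varepsilon/L',\rho_0)$ is near its upper limit. This gives
$$\liminf_n n^\beta R_n(F(0,1,\rho))\ge A^+.$$
On the other hand, fix any small $\varepsilon$ and apply Proposition 8 along $n=\lfloor\varepsilon^{-2}2^{i(2s+d)}\rfloor$, $i\to\infty$. It shows that the same lower limit is at most $a(\varepsilon,\rho)+C\varepsilon^{1-2\beta}$. Hence $A^+\le A^-(\rho)$ for every $\rho$, and so $A^+=A^-=A$.

**Conclusion.** The lower bound in Theorem 2 is (14) with $\psi=0$ and $L'\uparrow L$.

For the upper bound, take a step function $\bar v\ge v_{f_0}+\delta$. It dominates $v_f$ for all $f\in F$ when $\rho$ is small. Apply (13) with $\psi=f_0$ and let $\rho\to0$. Then let $\delta\to0$ and $\bar v\to v_{f_0}$ in $L_1$, which Riemann integrability permits. Positivity of $A$ follows from the Assouad bound in Section 6.1. ∎

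### 6.3 Proof of Theorem 3

The lower bound in (a) follows from (14), by restricting to small $\rho$. For the upper bound it suffices to treat an arbitrary sequence $f_n\in F$, because $\|v_f\|_r$ is bounded below on $F$.

**Case 1: $s=1$, or $d=1$ and $s\in\mathbb N$.** We show that $a(\sigma,\rho)$ does not depend on $\rho$. Then (11) and (13), with $\psi=f_0$, prove (a).

Given $u$, construct a periodic function $\bar u$ as follows.

* If $s=1$, extend $u$ by even reflections.
* If $d=1$, extend $u^{(s)}$ by zero and apply $\prod_{i=0}^{s-1}(1-\mathsf S^{2^i})$, where $\mathsf S$ is the unit shift. This is Prouhet's sign pattern. The result consists of $2^s$ signed copies of $u^{(s)}$ and has $s$ vanishing moments. It is therefore the $s$th derivative of a function supported on $[0,2^s]$. Extend that function periodically.

For integer $m$, the function $m^{-s}\bar u(m\,\cdot)$ has the same seminorm as $u$, and it tends uniformly to zero as $m\to\infty$. Its block law at $mN$ is a mixture of reflected or sign-changed copies of $\pi(u,N)$. By concavity, its Bayes risk is no smaller.

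**Case 2: $s\notin\mathbb N$ or $q=2$.** Here $sq>d$. Along a subsequence, $u_n=f_n-f_0$ converges to some $u$, both uniformly and in $\|\cdot\|_*$, and $f=f_0+u\in F$. We claim that for all $\delta,\rho'>0$ there is a smooth $\psi$ such that, along a further subsequence,
$$\limsup_n[u_n-\psi]\le L(f)+\delta,\qquad\|u-\psi\|_\infty<\rho'.\tag{15}$$

Suppose first that $q<\infty$. Then
$$[u_n-u]^q=[u_n]^q-[u]^q+o(1).$$
For $q=2$ this follows from weak convergence. For $s\notin\mathbb N$ we may assume that $Du_n\to Du$ almost everywhere. The identity is then the lemma of Brezis and Lieb (1983), which asserts it for every $L_q$-bounded, almost everywhere convergent sequence. Now choose a smooth $\psi$ close to $u$ in $\mathcal W$.

Suppose next that $q=\infty$. Take mollifications $\psi_i=u^{t_i}$ for $i=1,\dots,m$. For large $n$, we have $|D(u_n-\psi_i)|\le L+\delta/2$ unless $|x-y|$ lies in some interval $(h_i',h_i)$ with $h_i'>0$. At short distances this holds because $\psi_i$ is smooth. At long distances it holds because $\nabla^k(u_n-\psi_i)$ is uniformly small, and so $h_i\to0$ as $t_i\to0$.

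Choose the $t_i$ successively so small that these intervals are disjoint. Inside them the bound $2L$ still holds. The average $\psi$ of the $\psi_i$ therefore satisfies
$$[u_n-\psi]\le L+\delta/2+L/m.$$
This proves (15).

Apply (13) with center $f_0+\psi$, choosing first $\bar v$ by (11), then $\delta$, and then $\rho'$. We obtain
$$\limsup_n n^\beta R_n(\hat f_n,f_n)\le A\,L(f)^{1-2\beta}\|v_f\|_r^\beta.$$
This proves (a) in Case 2, and the upper bound in (b).

For the lower bound in (b), let $f\in F$. Mollify $f-f_0$, restore its integral by adding a constant, and multiply by a factor slightly below one. This gives functions $\psi$ that converge uniformly to $f-f_0$ and are admissible in (14) with any $0<L'<L(f)$. ∎

In particular, the limit in Theorem 1 exists when $s\notin\mathbb N$.

### 6.4 Existence of the limit for integer $s$

Let $\ell=\limsup n^\beta R_n(F)$. By (12), there are $f_n\in F$ along a subsequence such that $n^\beta R_n(\hat f_n,f_n)\to\ell$ and $u_n=f_n-f_0\to u$ in $\|\cdot\|_*$.

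Given $\gamma$, Section 6.1 and Proposition 8 provide $\bar v$ satisfying (11), some $\varepsilon<\varepsilon_0$, and matched $N_n$ with $O(u_n;N_n)\ge\ell-\gamma$. By Proposition 4, it suffices to construct, for *every* large multiple $N$ of $1/H$, some $f'\in F$ with
$$\|v_{f'}-\bar v\|_1\le\gamma^2,\qquad O(f'-f_0;N)\ge\ell-2\gamma.\tag{16}$$

Fix an $\eta$-cutoff and then a small $\delta$. Write $o_\delta(1)$ for quantities that tend to zero with $\delta$. Put $\bar q=q$ if $q<\infty$, and $\bar q=1$ otherwise. If $q=1$, then $\nabla^su$ may be a measure on the open cube, and integrals of its modulus refer to its total variation.

*Construction.* Let $\psi=u^t$, so that $[\psi]\le[u]\le L$. As $t\to0$, $\nabla^s\psi$ converges in measure to the absolutely continuous part of $\nabla^su$. By Lebesgue's differentiation theorem, we can choose $t\le\delta$ with $\|\psi-u\|_1\le\delta$, and then a dyadic refinement of the cells, with two properties:

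* $\nabla^s\psi$ oscillates by at most $\delta$ on each cube of the refinement.
* The cubes $E$ satisfying $\int_E|\nabla^s(u-\psi)|^{\bar q}\le\delta^{\bar q}|E|$ have total volume at least $1-\delta$.

Keep only these cubes $E$, and put $z^E=(1-\Pi)(u_n-\psi)_E$. For large $n$, Poincaré's inequality gives $\|z^E\|_*=o_\delta(1)$. When $q=\infty$, this also uses Ehrling's inequality. Fix one large $n$.

For large $N$, fill each $E$, apart from a vanishing fraction, with cubes $T$. Each $T$ contains as many blocks of side $1/N$ as $E$ contains blocks of side $1/N_n$. Apply Lemma 1 with base function $\psi$ and $z^T=z^E$.

*The seminorm.* We have
$$D\psi_T+\chi Dz^E=(1-\chi)D\psi_E+\chi D(u_n)_E+O(\delta).$$
For $q=\infty$ this gives $[\tilde u]\le L+o_\delta(1)$.

For $q<\infty$, let $\tilde\chi$ be the sum of the copies of $\chi$ on the cubes $E$. By convexity,
$$[\tilde u]^q\le\int(1-\tilde\chi)|\nabla^s\psi|^q+\int\tilde\chi|\nabla^su_n|^q+o_\delta(1).$$
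Since $[\psi]\le[u]$, the choice of the cubes $E$ bounds the first integral by $\int(1-\tilde\chi)|\nabla^su|^q+o_\delta(1)$. By weak lower semicontinuity, this is at most $\int(1-\tilde\chi)|\nabla^su_n|^q+o_\delta(1)$, provided $n$ was chosen large. So again $[\tilde u]\le L+o_\delta(1)$.

*The other constraints.* As $N\to\infty$, $\tilde u\to\psi$ uniformly. So the remaining constraints of $F$ are violated by at most $o_\delta(1)$. In the density model, subtract $\int\tilde u$ from $\tilde u$. Then $f'=f_0+\theta\tilde u\in F$ for some $\theta=1-o_\delta(1)$ with $\theta\le1$. By (11), the first part of (16) holds for small $\delta$.

*The oracle.* In the copy of $I^\circ$ inside each $T$, the blocks of $\tilde u$ equal the corresponding blocks of $u_n$ in $E$, up to polynomials of degree at most $k$ and a uniform $O(\delta)$. For small $\delta$, these account for a fraction at least $1-3\eta$ of the blocks in every cell. Lemma 2(c) gives
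$$O(\tilde u;N)\ge O(u_n;N_n)-C\kappa(3\eta).$$
Scaling and monotonicity in the noise level give $O(\theta\tilde u)\ge\theta O(\tilde u)$. Choosing $\eta$ and then $\delta$ small proves (16).

Hence $\liminf n^\beta R_n(F)\ge\ell$. Together with (12), this completes the proof of Theorem 1. ∎
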